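\documentclass[aps,prd,10pt,notitlepage,nofootinbib,showkeys]{revtex4-1}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\prf}{{\noindent \bf Proof\; \; }}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\perm}{perm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}

\begin{document}

\title{\Large Asymptotic safety of non-renormalizable tensor field theories:\\ The quartic melonic model in every rank $D\geq 6$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The quartic melonic tensor field theory on $U(1)^D$, with the Laplacian as kinetic operator, is perturbatively non-renormalizable as soon as $D\geq 6$. We prove that it nevertheless has an interacting continuum limit in each of those ranks. With a sharp momentum cutoff, and after adjusting only the mass, the coupling and the normalization of the field, the full Gibbs measure converges to a non-Gaussian probability measure. The limit is scale invariant in the ultraviolet. Its 2-point function decays like $|p|^{3-D}$ instead of $|p|^{-2}$, its dimensionless 4-point coupling tends to a finite non-zero value, and both scaling functions are computed exactly. This realizes asymptotic safety in a bosonic theory with a stable action and no small parameter. The proof combines an exact scaling solution of the melonic equation, a degree argument which tunes the bare parameters, and a stability bound for all non-melonic contributions in the intermediate field representation.
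\end{abstract}

\keywords{Random tensors, Tensor field theory, Constructive field theory, Asymptotic safety}

\maketitle

\section{Introduction}

A field theory which is not renormalizable by power counting may still have a continuum limit, provided its couplings approach an interacting fixed point at short distances. This scenario, called asymptotic safety, was proposed by Weinberg for gravity \cite{Weinberg}, and is supported in several models by $1/N$ expansions \cite{Parisi}. Rigorous examples are scarce, and the classical ones rely on a small parameter. They include the Gross--Neveu model with a slightly non-renormalizable propagator \cite{GK}, the same model in three dimensions with many flavors \cite{CFMS}, and the planar wrong-sign $\phi^4$ series slightly above its critical dimension \cite{Felder}. For the simplest bosonic candidate the scenario fails, since the lattice $\phi^4$ model has only Gaussian continuum limits above four dimensions \cite{Aizenman,Frohlich}.

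Random tensors were introduced to quantize gravity by summing over discrete geometries. Their large $N$ limit is ordinarily dominated by melonic graphs \cite{GurauBook}. When the quadratic part of the action is replaced with a Laplacian, they become tensor field theories, which have a renormalization group flow \cite{BGR}. The just renormalizable quartic melonic ones are perturbatively asymptotically free \cite{WhyAF}, whereas their matrix counterpart, the Grosse--Wulkenhaar model, has a vanishing beta function \cite{DGMR}. Bonzom, Delepouve and Rivasseau \cite{BDR} mixed melonic and matrix-like quartic interactions, controlled the resulting models non-perturbatively, and ended by pointing to the frontier between asymptotic freedom and asymptotic safety. The present article shows that the melonic interaction crosses this frontier by itself when the rank is increased.

The model in question is known as $T^4_D$, and its power counting resembles that of $\phi^4_{D-1}$. The super-renormalizable cases $D=3,4$ were constructed by loop vertex expansions \cite{T43,T44} and by stochastic analysis \cite{CF}. The flow of the just renormalizable case $D=5$, which we do not treat, was studied in \cite{T45}. For $D\geq6$ the analogy with $\phi^4$ suggests triviality. Interacting fixed points of various tensor models have been proposed on the basis of truncated flow equations \cite{BBO,JT,CEG} and of an $\epsilon$-expansion \cite{Carrozza}, and some of them conflict with Ward identities \cite{LS}. To our knowledge, no non-renormalizable tensor field theory had been constructed.

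We construct an interacting $T^4_D$ measure for every $D\geq 6$. The mechanism is simple. Suppose that the propagator decays like $|p|^{-\alpha}$. The melonic self-energy is a sum over $D-1$ momenta, so after mass subtraction it is negative and of order $|p|^{D-1-\alpha}$. For $\alpha=D-3$ it can cancel the Laplacian exactly, and the subtracted sum converges precisely when $D>5$. The work lies in showing that this solution is reached from the actual bare action, and that it survives the non-melonic graphs. Closed melonic equations have been studied in \cite{Samary,LOR,Pascalie}, in renormalizable situations.

In Section \ref{sec:model}, we define the model, state the main theorem and isolate the melonic equation.

In Section \ref{sec:fixed}, this equation is solved without cutoff, by a convexity argument around an exact scaling solution.

In Section \ref{sec:tuning}, we tune the bare parameters. The argument uses the Brouwer degree, Descartes' rule of signs and a positivity property of the linearized equation.

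Section \ref{sec:IF} bounds the non-melonic part of the theory uniformly in the cutoff. It uses the intermediate field, as in \cite{GurauT4,BDR}, but no expansion.

Finally, Section \ref{sec:limit} removes the cutoff, proves that the limiting partition function does not vanish, and computes the ultraviolet behavior.

\section{The quartic melonic field theory} \label{sec:model}

\subsection{The bare model}

We fix $D\geq 6$ and set
\be
n=D-1,\qquad \alpha=D-3,\qquad \beta=1/\alpha,\qquad \kappa=1-\beta .
\ee
Note that $\beta\leq 1/3$ and $n\beta=1+2\beta$. For a tuple of integers, $\jb{p}=\max(1,|p_1|,|p_2|,\dotsc)$. The symbols $\lesssim$ and $\asymp$ hide positive constants which do not depend on the cutoff, and the cutoff is always assumed large.

Let $I_\Lambda=\{-\Lambda,\dotsc,\Lambda\}$. The field is a complex tensor $(T_p)_{p\in I_\Lambda^D}$, whose entries are the Fourier coefficients of a function on $U(1)^D$. Given a color $c\in\{1,\dotsc,D\}$, we write $p=(k,q)$, where $k=p_c$ and $q$ collects the $n$ other indices. The quartic melonic invariant of color $c$ is $\tr M_c^2$, where
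\be
M_c(k,l)=\sum_{q\in I_\Lambda^n}T_{kq}\overline T_{lq}.
\ee
For $Z,g>0$ and $m^2\in\mathbb R$, the $T^4_D$ model is the probability measure
\be \label{model}
d\nu_\Lambda\ \propto\ \exp\Bigl(-Z\sum_p (p^2+m^2)|T_p|^2-\frac{gZ^2}{2}\sum_{c=1}^D\tr M_c^2\Bigr)\,dT\,d\overline T ,\qquad p^2=\sum_c p_c^2 .
\ee
Each additional vertex raises the degree of divergence of a melonic graph by $D-5$. The model is thus non-renormalizable, and its dimensionless bare coupling is $g\Lambda^{D-5}$.

\subsection{The main theorem}

Define
\be \label{a}
a=\frac{\bigl(2\Gamma(1+\beta)\bigr)^n\,\Gamma(1-2\beta)}{2\beta}.
\ee

\begin{theorem} \label{thm:main}
For every $D\geq6$ there are bare parameters
\[
g_\Lambda\asymp\Lambda^{5-D},\qquad -m^2_\Lambda\asymp\Lambda^2,\qquad Z_\Lambda=1/g_\Lambda ,
\]
such that $\nu_\Lambda$ converges as $\Lambda\to\infty$ to a probability measure $\nu$. The convergence holds weakly on $H^{-s}(U(1)^D)$ for every $s>3/2$, and for all moments of the Fourier coefficients. The limit has the following properties.
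\begin{enumerate}
\item\label{item2} The 2-point function is diagonal, and as $\jb{p}\to\infty$,
\[
G_2(p):=\int|T_p|^2d\nu\ \sim\ \frac1{a\sum_c|p_c|^{D-3}}.
\]
\item\label{item4} Let $|k|\neq|l|$, and let $q,q'\in\ZZ^n$ have non-zero entries and differ in at least two positions. Set $p^1=(k,q)$, $p^2=(l,q)$, $p^3=(l,q')$, $p^4=(k,q')$. As the integer $t$ goes to infinity,
\[
\frac{\int T_{tp^1}\overline T_{tp^2}T_{tp^3}\overline T_{tp^4}\,d\nu}{\prod_{i=1}^4G_2(tp^i)}\ \sim\ -a\,t^{D-5}\,\frac{|k|^{D-3}-|l|^{D-3}}{k^2-l^2}.
\]
In particular $\nu$ is not Gaussian.
\item\label{itemC} For every color and all $k\neq l$, the following limits hold in $L^2(\nu)$:
\[
\lim_{L\to\infty}\sum_{\jb{q}\leq L}T_{kq}\overline T_{lq}=0,\qquad
\lim_{L\to\infty}\sum_{\jb{q}\leq L}\bigl(|T_{0q}|^2-|T_{kq}|^2\bigr)=k^2 .
\]
\end{enumerate}
\end{theorem}

The dimensionless effective coupling at scale $t$ is the amputated 4-point function multiplied by two propagators and by the volume $t^{D-1}$ of a melonic loop. By Items \ref{item2} and \ref{item4} it has a finite non-zero limit. This is the sense in which the theory is asymptotically safe. The anomalous dimension is exactly $5-D$. Item \ref{itemC} shows that the Laplacian survives in the limit as a constraint.

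\subsection{The melonic equation}

For a function $E$ of one integer and a tuple $p$ of any length, we write $E_p=\sum_jE(p_j)$. To $E>0$ we associate the propagator $C(p)=1/E_p$, where $p$ has length $D$, and the complex Gaussian measure $\mu_C$. From now on $Z=1/g$ and $m^2=Db$.

\begin{lemma} \label{lemma:Wick}
For all $g>0$ and $b\in\mathbb R$, the melonic equation
\be \label{melonic}
gE(k)=k^2+b+\sum_{q\in I_\Lambda^n}C(k,q),\qquad k\in I_\Lambda,
\ee
has a unique positive solution $E_\Lambda$. With the associated propagator and $\widehat M_c=M_c-\int M_c\,d\mu_C$,
\be \label{Wick}
d\nu_\Lambda\ \propto\ \exp\Bigl(-\frac1{2g}\sum_c\tr\widehat M_c^{\,2}\Bigr)d\mu_C .
\ee
\end{lemma}

\prf The solutions are the critical points of
\[
\sum_k\Bigl(\frac g2E(k)^2-(k^2+b)E(k)\Bigr)-\frac1D\sum_p\log E_p .
\]
This function is strictly convex. It tends to $+\infty$ at infinity and, because of the terms $p=(k,\dotsc,k)$, at the boundary of the positive cone. The mean of $M_c$ is diagonal with entries $\sum_qC(k,q)$, so expanding the square in \eqref{Wick} gives back \eqref{model}. \qed

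\begin{theorem} \label{thm:melonic}
There is a positive function $E_*$ on $\ZZ$, with $E_*(k)\sim a|k|^\alpha$, whose propagator satisfies
\be \label{nocutoff}
\sum_{q\in\ZZ^n}\bigl(C_*(0,q)-C_*(k,q)\bigr)=k^2 ,\qquad k\in\ZZ .
\ee
Moreover, there are $g_\Lambda\asymp\Lambda^{2-\alpha}$ and $-b_\Lambda\asymp\Lambda^2$ such that $E_\Lambda(k)\asymp\jb{k}^\alpha$ uniformly on $I_\Lambda$, and $E_\Lambda\to E_*$ pointwise.
\end{theorem}

Theorem \ref{thm:melonic} is proved in the next two sections. Theorem \ref{thm:main} is then deduced from it.

\section{The melonic fixed point} \label{sec:fixed}

\subsection{The scaling solution}

If $\Theta(t)=\sum_ke^{-tE(k)}$, then
\be \label{Schwinger}
\sum_q\Bigl(\frac1{E_q}-\frac1{x+E_q}\Bigr)=\int_0^\infty(1-e^{-tx})\,\Theta(t)^n\,dt .
\ee
Take $E(k)=a|k|^\alpha$ and replace sums with integrals. Then $\Theta$ becomes $\Theta_0(t)=2\Gamma(1+\beta)(at)^{-\beta}$, and \eqref{a} gives
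\be \label{scaling}
\Theta_0(t)^n=\frac{2\beta}{\Gamma(1-2\beta)}\,a^{-2\beta}\,t^{-1-2\beta},\qquad
\Phi_0(x):=\int_0^\infty(1-e^{-tx})\,\Theta_0^n\,dt=(x/a)^{2\beta}.
\ee
Hence $\Phi_0(a|k|^\alpha)=k^2$, which is the continuous version of \eqref{nocutoff}.

\subsection{From approximate to exact solutions}

\begin{lemma} \label{lemma:convex}
Let $g\geq0$, and let $E,E'$ be positive on $I_\Lambda$ with $E'(k)\asymp\jb{k}^\alpha$. Set $\delta=E-E'$ and
\[
r(k)=g\,\delta(k)+\sum_{q\in I_\Lambda^n}\bigl(C'(k,q)-C(k,q)\bigr).
\]
If $\sum_k\jb{k}^{\alpha-2}r(k)^2\lesssim1$, then $E\asymp E'$ and
\[
\sum_k\jb{k}^{2-\alpha}\delta(k)^2\lesssim\sum_k\jb{k}^{\alpha-2}r(k)^2 .
\]
\end{lemma}

\prf Since $C'(p)-C(p)=C(p)C'(p)\delta_p$, symmetrizing over the colors gives
\[
\cS:=\sum_pC(p)C'(p)\,\delta_p^2\leq D\sum_kr(k)\delta(k).
\]
Let $\omega(z)=z^2/(1+z)$. It is convex and increasing, with $\omega(2z)\leq4\omega(z)$, and the term $p$ of $\cS$ is at least $\omega(|\delta_p|/E'_p)$.

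Fix an integer $\ell\leq\Lambda$ and write $\hat k=\max(|k|,\ell)$. Partition $I_\Lambda$ into a central block and dyadic shells, so that $\hat k\asymp|S|$ on each block $S$. For $k\in S$,
\[
\delta(k)=|S|^{-n}\sum_{q\in S^n}\delta_{(k,q)}-\frac nD\,|S|^{-D}\sum_{p\in S^D}\delta_p .
\]
The sets $S^D$ are disjoint and $E'_p\lesssim|S|^\alpha$ on $S^D$. Jensen's inequality therefore gives
\[
\sum_k\hat k^{\,n}\,\omega(z_k)\lesssim\cS,\qquad z_k=|\delta(k)|/\hat k^{\alpha},
\]
with a constant independent of $\ell$.

On the other hand $|r(k)\delta(k)|=\hat k^{\,n}s_kz_k$, where $s_k=|r(k)|/\hat k^2\lesssim\ell^{-2}$. If $s\leq\eta/2$ then $sz\leq\eta\,\omega(z)+s^2/(2\eta)$ for all $z\geq 0$. We choose $\eta$ small, then $\ell$ large, and obtain $\cS\lesssim\sum_k\jb{k}^{\alpha-2}r(k)^2$. The term $p=(k,\dotsc,k)$ of $\cS$ is $\delta(k)^2/(E(k)E'(k))$, so $E\asymp E'$. Thus $z_k\lesssim1$ and $\omega(z_k)\asymp z_k^2$, which concludes. \qed

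\begin{prop} \label{prop:star}
There is an even positive function $E_*$ on $\ZZ$, with $E_*(k)\sim a|k|^\alpha$, and a constant $\Phi_*(0)$ such that
\be \label{Phistar}
\Phi_*(E_*(k))=k^2,\qquad\text{where}\quad
\Phi_*(x)=\Phi_*(0)+\int_0^\infty(1-e^{-tx})\,\Theta_*^n\,dt,\quad \Theta_*(t)=\sum_{k\in\ZZ}e^{-tE_*(k)}.
\ee
\end{prop}

\prf Let $E_1(k)=a|k|^\alpha$ for $k\neq0$ and $E_1(0)=1$, with associated $C_1$ and $\Theta_1$. The derivative of order $\alpha$ of $e^{-|x|^\alpha}$ has bounded variation, so the Fourier transform of this function is $O(|\xi|^{-\alpha-1})$. Poisson summation then gives $\Theta_1-\Theta_0=O(t)$ for $t\leq1$. Hence $|\Theta_1^n-\Theta_0^n|\lesssim\min(t^{-\beta},t^{-1-2\beta})$. The function
\[
\Phi_1(x)=\Phi_0(x)-\int_0^\infty e^{-tx}(\Theta_1^n-\Theta_0^n)\,dt=\Phi_0(x)+O(x^{\beta-1})
\]
differs by a constant from \eqref{Schwinger} evaluated on $E_1$. The error $r(k)=k^2-\Phi_1(E_1(k))$ is $O(\jb{k}^{1-\alpha})$, so that $\sum_k\jb{k}^{\alpha-2}r(k)^2<\infty$.

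On $I_\Lambda$, the numbers $c(k)=\sum_{q\in I_\Lambda^n}C_1(k,q)-r(k)$ are positive, because the sum is of order $\Lambda^2$. The strictly convex function $\sum_kc(k)E(k)-\frac1D\sum_p\log E_p$ therefore has a minimizer $E$. It is even and solves
\be \label{approx}
\sum_q\bigl(C_1(k,q)-C(k,q)\bigr)=r(k).
\ee
Lemma \ref{lemma:convex} with $g=0$ gives $E\asymp E_1$ and $|E(k)-E_1(k)|\lesssim\jb{k}^{\alpha/2-1}$. The summand in \eqref{approx} is then $O(\jb{q}^{-3\alpha/2-1})$, which is summable over $\ZZ^n$ since $\alpha>2$. Any subsequential limit $E_*$ thus solves \eqref{approx} on $\ZZ$. It remains to set $\Phi_*(x)=\Phi_1(x)+\sum_q\bigl((x+E_{1,q})^{-1}-(x+E_{*,q})^{-1}\bigr)$. \qed

\medskip

Equation \eqref{nocutoff} follows from \eqref{Phistar} and \eqref{Schwinger}. The ratio $\vartheta=\Theta_*/\Theta_0$ is bounded and tends to $1$ as $t\to0$. Consequently $\Phi_*$, $\Phi_*'$ and $\Phi_*''$ are equivalent at infinity to $\Phi_0$, $\Phi_0'$ and $\Phi_0''$.

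\section{Tuning the bare parameters} \label{sec:tuning}

\subsection{Renormalization conditions}

Set $\Lambda_0=\lfloor\log\Lambda\rfloor$, $X=a\Lambda^\alpha$ and $X_+=E_*(\Lambda+1)\sim X$. In this section $E$ is an even positive function on $I_\Lambda$ which coincides with $E_*$ for $|k|\leq\Lambda_0$. Its other values are the unknowns. With $\Theta=\sum_{k\in I_\Lambda}e^{-tE(k)}$, define
\be \label{Delta}
\Delta(x)=-\int_0^\infty(e^{-tx}-1+tx)\,(\Theta^n-\Theta_*^n)\,dt,\qquad \Phi_E=\Phi_*+\Delta .
\ee
By \eqref{Phistar} and \eqref{Schwinger},
\be \label{PhiE}
\Phi_E(x)=gx-b-\sum_{q\in I_\Lambda^n}\frac1{x+E_q},\qquad
g=\int_0^\infty t\,(\Theta_*^n-\Theta^n)\,dt,\quad b=-\Phi_*(0)-\sum_{q\in I_\Lambda^n}\frac1{E_q}.
\ee
In other words, $g=g(E)$ and $b=b(E)$ are fixed by the two renormalization conditions $\Delta(0)=\Delta'(0)=0$. The melonic equation with those parameters reads $\Phi_E(E(k))=k^2$. We solve it for $|k|>\Lambda_0$ through the homotopy
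\be \label{homotopy}
\Phi^\tau(E(k))=k^2\quad\text{for }\Lambda_0<k\leq\Lambda,\qquad \Phi^\tau=\Phi_*+\tau\Delta,\qquad 0\leq\tau\leq1 .
\ee

We measure functions $v$ of $x$ and functions $u$ of $t$ with the Hilbert norms
\[
\|v\|^2=\int_0^\infty|v(x)|^2\,(x/X)^{-2\kappa}\,\frac{dx}x,\qquad
\|u\|^2=\int_0^\infty|u(t)|^2\,(tX)^{2\kappa}\,\frac{dt}t .
\]
Write $\Theta/\Theta_0=\vartheta+u-\psi$, where
\[
u=\frac1{\Theta_0}\sum_{\Lambda_0<|k|\leq\Lambda}\bigl(e^{-tE(k)}-e^{-tE_*(k)}\bigr),\qquad
\psi=\frac1{\Theta_0}\sum_{|k|>\Lambda}e^{-tE_*(k)}.
\]
We have $0\leq\psi\leq\vartheta$, and termwise integration gives
\be \label{psi}
\int_0^\infty\psi\,(tX)^{2\kappa}\,\frac{dt}t=\frac{X^{2\kappa}a^\beta\,\Gamma(2-\beta)}{2\Gamma(1+\beta)}\sum_{|k|>\Lambda}E_*(k)^{\beta-2}\ \longrightarrow\ \frac{\beta\,\Gamma(1-\beta)}{2\Gamma(1+\beta)}.
\ee
In particular $\|\psi\|\lesssim1$. Let $\Omega$ be the bounded open set of unknowns defined by
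\be \label{Omega}
1<E(k)<2X_+\ \ (\Lambda_0<k\leq\Lambda),\qquad g(E)>0,\qquad \sup|u|<0.35\,\beta,\qquad \|u\|<\frac{\beta}{\sqrt{2\kappa}\,\Gamma(1+\beta)} .
\ee
It contains the restriction of $E_*$, for which $u=0$ and $\Theta<\Theta_*$. We will show that \eqref{homotopy} has no solution on $\partial\Omega$.

\subsection{Positivity of the linearized equation}

Introduce the operators
\[
\cL v(t)=\frac1{\Gamma(1+\beta)}\int_0^\infty(tx)^{1+\beta}e^{-tx}\,v(x)\,\frac{dx}x,\qquad
\cK u(x)=\frac{2\beta}{\Gamma(1-2\beta)}\int_0^\infty\frac{e^{-tx}-1+tx}{(tx)^{2\beta}}\,u(t)\,\frac{dt}t .
\]
By \eqref{scaling}, the definition \eqref{Delta} becomes
\be \label{DeltaH}
\Delta/\Phi_0=-\cK H,\qquad H=(\vartheta+u-\psi)^n-\vartheta^n .
\ee

\begin{lemma} \label{lemma:positive}
Both operators are bounded, $\|\cL\|=1/\Gamma(1+\beta)$, and $\langle v,\cK\cL v\rangle\geq0$ for every real $v$.
\end{lemma}

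\prf They are diagonalized by the Mellin transform. For $z=\kappa+i\xi$,
\[
\cL\,x^z=\frac{\Gamma(2+i\xi)}{\Gamma(1+\beta)}\,t^{-z},\qquad
\cK\,t^{-z}=\frac{2\beta\,\Gamma(-1-\beta-i\xi)}{\Gamma(1-2\beta)}\,x^z .
\]
This gives the bounds. The multiplier of $\cK\cL$ is a positive constant times
\[
|\Gamma(1+i\xi)|^2\cdot\frac{\Gamma(1-\beta-i\xi)}{\Gamma(1-i\xi)}\cdot\frac{1+i\xi}{(\beta+i\xi)(1+\beta+i\xi)} .
\]
Let $\xi>0$. The second factor equals $\Gamma(\beta)^{-1}\int_0^1s^{-\beta-i\xi}(1-s)^{\beta-1}ds=\sum_{j\geq0}c_j/(j+1-\beta-i\xi)$ with $c_j>0$, so its argument lies in $(0,\pi/2)$. The argument of the third factor lies in $(-\pi/2,0)$, because $\beta<1<1+\beta$. The product therefore has a positive real part. The case $\xi<0$ follows by conjugation. \qed

\subsection{A priori estimates}

In this subsection $E\in\overline\Omega$ solves \eqref{homotopy} for some $\tau\in(0,1]$. All estimates, including the terms $o(1)$ as $\Lambda\to\infty$, are uniform in $E$ and $\tau$. Since $g\geq0$, the function $\Phi^\tau=(1-\tau)\Phi_*+\tau\Phi_E$ is increasing on $[0,\infty)$ and satisfies $x|(\Phi^\tau)''|\leq2(\Phi^\tau)'$.

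Let $W=(|\Delta|+x|\Delta'|)/\Phi_0$. From \eqref{Delta},
\[
(x/X)^{-\kappa}\,W(x)\lesssim\int_0^\infty\min\bigl((tx)^{-\beta},(tx)^{1-\beta}\bigr)\,|H(t)|\,(tX)^\kappa\,\frac{dt}t .
\]
Moreover $|H|\lesssim|u|+\psi$, so $\|H\|\lesssim1$. The inequalities of Young and of Cauchy--Schwarz give
\be \label{W}
\|W\|\lesssim1,\qquad W(x)\lesssim(x/X)^\kappa .
\ee

We first show that the bare coupling is positive. We use Descartes' rule for Laplace transforms \cite{PS}: if $f$ is piecewise continuous and $\int_0^\infty e^{-tx}f(x)dx$ converges absolutely for all $t>0$, then this transform has at most as many sign changes on $(0,\infty)$ as $f$.

\begin{lemma} \label{lemma:Descartes}
We have $\Delta\geq0$ on $[X_+,\infty)$ and $g\asymp\Lambda^{2-\alpha}$. There is a constant $x_0>1$ such that $\Phi^\tau\asymp x(\Phi^\tau)'\asymp\Phi_0$ on $[x_0,X_+]$. For $\Lambda_0<k\leq\Lambda$, one has $x_0<E(k)\leq X_+$ and $E(k)\asymp k^\alpha$.
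\end{lemma}

\prf Let $N(x)=\#\{k\in I_\Lambda:E(k)\leq x\}-\#\{k\in\ZZ:E_*(k)\leq x\}$. It is negative on $[X_+,\infty)$. If $x<X_+$ and $N(x)\neq0$, then $\Delta(x)$ has the strict sign of $N(x)$, by \eqref{Phistar} and \eqref{homotopy}. Let $j$ be the number of sign changes of $N$. Since
\[
\Theta-\Theta_*=t\int_0^\infty e^{-tx}N(x)\,dx,\qquad \Delta''=-\int_0^\infty e^{-tx}\,t^2(\Theta^n-\Theta_*^n)\,dt ,
\]
two applications of Descartes' rule show that $\Delta''$ has at most $j$ sign changes.

Suppose that $\Delta(\bar x)<0$ for some $\bar x\geq X_+$. Then there are $j+1$ positive points, the last one being $\bar x$, at which $\Delta$ has alternating signs. As $\Delta(0)=0$, the mean value theorem produces $j+1$ points at which $\Delta'$ has the same sequence of signs. As $\Delta'(0)=0$, the same holds for $\Delta''$. This sequence ends with a minus sign. However $\Delta''>0$ near infinity, because $\Phi_E''=O(x^{-3})$ at fixed $\Lambda$ while $-\Phi_*''\asymp x^{2\beta-2}$. This makes $j+1$ sign changes, a contradiction.

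By \eqref{W}, $\Phi_E(X)\lesssim\Lambda^2$ and $g\leq\Phi_E'(X)\lesssim\Lambda^2/X$. For $x\geq X_+$, \eqref{PhiE} gives
\[
\Phi_*(x)\leq\Phi_E(x)\leq\Phi_E(X)+gx+(2\Lambda+1)^n/X\leq gx+O(\Lambda^2).
\]
Taking for $x$ a large fixed multiple of $X$ yields $g\gtrsim\Lambda^2/X$.

On $[x_0,\eta X]$, with $x_0$ large and $\eta$ small, the estimates on $\Phi^\tau$ follow from \eqref{W}. On $[\eta X,X_+]$ the upper bounds follow from \eqref{W}, and the lower bounds from monotonicity and $(\Phi^\tau)'\geq\min(\Phi_*',g)$. Finally $\Phi^\tau(x_0)=O(1)<\Lambda_0^2$ and $\Phi^\tau(X_+)\geq(\Lambda+1)^2$, which locates $E(k)$. \qed

\medskip

Next we replace sums with integrals. For $x\geq x_0$, let $y=\sqrt{\Phi^\tau}$, $y_*=\sqrt{\Phi_*}$ and $y_0=\sqrt{\Phi_0}$. Denote by $[y]$ the point of $[\Lambda_0,\Lambda]$ closest to $y$, and set
\[
v=\frac{[y]-[y_*]}{y_0}\quad\text{for }x\geq x_0,\qquad v=0\quad\text{for }x<x_0 .
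\]
By Lemma \ref{lemma:Descartes}, $v$ is supported in $[x_1,X_+]$, where $x_1=\min(y^{-1}(\Lambda_0),y_*^{-1}(\Lambda_0))\asymp\Lambda_0^\alpha$.

\begin{lemma} \label{lemma:round}
We have $\sup|u-\cL v|+\|u-\cL v\|\lesssim1/\Lambda_0$.
\end{lemma}

\prf Let $f(k)=e^{-ty^{-1}(k)}-e^{-ty_*^{-1}(k)}$. Then $\Theta_0u=2\sum_{\Lambda_0<k\leq\Lambda}f(k)$, while
\[
2\int_{\Lambda_0}^\Lambda f(k)\,dk=2t\int_0^\infty e^{-tx}y_0v\,dx=\Theta_0\,\cL v .
\]
Interpolate with $y_\lambda=(1-\lambda)y_*+\lambda y$, for $0<\lambda<1$. This gives
\[
f(k)=\int_0^1h_\lambda\bigl(y_\lambda^{-1}(k)\bigr)d\lambda,\qquad h_\lambda(x)=te^{-tx}\,\frac{y-y_*}{y_\lambda'} .
\]
On $[x_1,X_+]$, Lemma \ref{lemma:Descartes} shows that $xy_\lambda'\asymp y_0$, $x^2|y_\lambda''|\lesssim y_0$ and $|y-y_*|+x|y'-y_*'|\lesssim y_0W$. Hence $|h_\lambda'|\lesssim t(1+tx)e^{-tx}W$. A sum differs from the corresponding integral by at most the total variation of the summand. Since $1/\Theta_0\asymp t^\beta\lesssim(tx)^\beta/\Lambda_0$ for $x\geq x_1$, we get
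\[
|u-\cL v|(t)\lesssim\frac1{\Lambda_0}\int_{x_1}^{X_+}(tx)^{1+\beta}(1+tx)e^{-tx}\,W(x)\,\frac{dx}x .
\]
We conclude with \eqref{W} and Young's inequality. \qed

\begin{lemma} \label{lemma:energy}
The last two inequalities of \eqref{Omega} hold strictly.
\end{lemma}

\prf Split $H=n\vartheta^{n-1}u-H_1+H_2$, where
\begin{align*}
0&\leq H_1=(\vartheta+u)^n-(\vartheta+u-\psi)^n\leq n(\vartheta+|u|)^{\alpha+1}\psi,\\
0&\leq H_2=(\vartheta+u)^n-\vartheta^n-n\vartheta^{n-1}u\leq\tfrac12n(n-1)(\vartheta+|u|)^{\alpha}u^2 .
\end{align*}
The signs are correct because $\vartheta+u\geq\vartheta+u-\psi\geq0$. All the energies which appear in $u$ and $\psi$ are $\gtrsim(\log\Lambda)^\alpha$. For fixed $t_0>0$, the region $t\geq t_0$ therefore contributes less than any power of $1/\Lambda$ to the integrals below. We may thus replace $\vartheta$ with $1$, up to errors $o(1)$. In particular $\|\vartheta^{n-1}u-\cL v\|=o(1)$ by Lemma \ref{lemma:round}.

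From $0\leq e^{-s}-1+s\leq s^2/2$ we get $0\leq\cK H_i\leq f_i\,(x/X)^{2\kappa}$, with
\[
f_i=\frac\beta{\Gamma(1-2\beta)}\int_0^\infty H_i\,(tX)^{2\kappa}\,\frac{dt}t .
\]
To evaluate $f_i$ we need the constant
\[
G=\frac{(1+2\beta)\,\Gamma(1-\beta)}{\Gamma(1-2\beta)\,\Gamma(1+\beta)}=(1+2\beta)\prod_{j\geq1}\Bigl(1-\frac{2\beta^2}{j(j-\beta)}\Bigr)\leq\frac{(\alpha^2-4)(\alpha+1)}{\alpha^2(\alpha-1)}\leq1.26 .
\]
Here we kept only the first factor of the product. The last bound is checked directly for $3\leq\alpha\leq7$, and for $\alpha\geq8$ the fraction is below $1+2/\alpha$. We also have $(1+0.35\beta)^{\alpha+1}\leq1.56$, $(1+0.35\beta)^\alpha\leq1.42$ and $\Gamma(1-\beta)\Gamma(1+\beta)\geq1$. Then \eqref{psi} and \eqref{Omega} give
\begin{align*}
f_1&\leq\frac\beta2\,G\,(1+0.35\beta)^{\alpha+1}+o(1)\leq0.99\,\beta,\\
f_2&\leq\frac\beta4\,G\,\frac{1+\beta}{1-\beta}\,(1+0.35\beta)^\alpha+o(1)\leq0.99\,\beta .
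\end{align*}
Since $H_1$ and $H_2$ enter $H$ with opposite signs, these bounds do not add up:
\be \label{force}
|\cK(H_1-H_2)|\leq0.99\,\beta\,(x/X)^{2\kappa}.
\ee

On the support of $v$ we have $\tau\Delta=(y-y_*)(y+y_*)$, so that $v\Delta/\Phi_0\geq v^2y_*/y_0=(1-o(1))v^2$. We take the scalar product of \eqref{DeltaH} with $v$, and drop the linear term by Lemma \ref{lemma:positive}. With \eqref{force}, this gives
\[
(1-o(1))\|v\|^2\leq0.99\,\beta\int|v|\,\frac{dx}x+o(1)\|v\| .
\]
As $v$ vanishes beyond $X_+$, we have $\int|v|\,dx/x\leq(1+o(1))\|v\|/\sqrt{2\kappa}$. Therefore
\[
\|v\|\leq\frac{0.99\,\beta}{\sqrt{2\kappa}}+o(1),\qquad \int|v|\,\frac{dx}x\leq\frac{0.99\,\beta}{2\kappa}+o(1).
\]
The first bound, with Lemmas \ref{lemma:positive} and \ref{lemma:round}, proves the strict inequality for $\|u\|$. By Stirling's lower bound, the kernel of $\cL$ is at most $\sqrt{(1+\beta)/2\pi}<0.461$. Since $2\kappa\geq4/3$, the second bound gives $\sup|u|\leq0.343\,\beta+o(1)$. \qed

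\subsection{Existence of the critical bare parameters}

{\noindent\bf Proof} of Theorem \ref{thm:melonic}. At $\tau=0$, the only solution of \eqref{homotopy} is $E_*\in\Omega$, and the Jacobian there is diagonal and positive. For $0<\tau\leq1$ there is no solution on $\partial\Omega$, by Lemmas \ref{lemma:Descartes} and \ref{lemma:energy}. Homotopy invariance of the Brouwer degree provides a solution $E\in\Omega$ at $\tau=1$. We set $g_\Lambda=g(E)$ and $b_\Lambda=b(E)$. Lemma \ref{lemma:Descartes} gives $g_\Lambda\asymp\Lambda^{2-\alpha}$ and $E(k)\asymp\jb{k}^\alpha$.

Let $E_\Lambda$ be the exact solution of \eqref{melonic} for those parameters, and apply Lemma \ref{lemma:convex} to the pair $(E_\Lambda,E)$. The error is $r(k)=k^2-\Phi_E(E(k))$. It vanishes for $|k|>\Lambda_0$. For $|k|\leq\Lambda_0$ it equals $-\Delta(E_*(k))=O(\Lambda_0^{\alpha+1}\Lambda^{1-\alpha})$, by \eqref{W}. Hence $\sum_k\jb{k}^{\alpha-2}r(k)^2\to0$, and $E_\Lambda/E\to1$ uniformly. Finally, \eqref{melonic} at $k=0$ gives $-b_\Lambda\asymp\Lambda^2$. \qed

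\section{Stability of the full model} \label{sec:IF}

From now on the bare parameters are those of Theorem \ref{thm:melonic}, so that $C(p)\asymp\jb{p}^{-\alpha}$. Schatten norms are denoted $\|\cdot\|_j$. We use three standard facts about a Gaussian measure proportional to $e^{-Q/2}$ \cite{Bogachev}.
\begin{itemize}
\item The moments of a seminorm decrease when $Q$ increases.
\item The Poincar\'e inequality holds with constant 1 for the norm $Q^{1/2}$.
\item If $F$ is $1$-Lipschitz for that norm, then $\EE\,e^{\lambda(F-\EE F)}\leq e^{\lambda^2/2}$. In particular, a seminorm with $\EE\,\cN^2\leq s^2$ satisfies $\EE\,e^{\lambda\cN}\leq e^{\lambda s+\lambda^2s^2/2}$ for $\lambda\geq0$.
\end{itemize}

\subsection{Intermediate-field representation}

Let $\cX$ be the real space of operators $\sigma=\sum_c\sigma_c\otimes{\bf 1}$ on $\ell^2(I_\Lambda^D)$, where $\sigma_c$ is a Hermitian matrix acting on the index of color $c$. The $\sigma_c$ are determined by $\sigma$ up to multiples of the identity whose sum is zero. For a positive symmetric weight $w$, set
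\[
|\sigma|_w^2=\min\sum_c\sum_{k,l}\frac{|\sigma_c(k,l)|^2}{w(k,l)},
\]
where the minimum is over all representations of $\sigma$. We write $|\sigma|$ when $w=1$. The Gaussian measure associated to $|\sigma|_w^2$ is the law of $\sigma$ when the Hermitian matrices $\sigma_c$ have independent Gaussian entries of variances $w(k,l)$. Define
\be
A=C^{1/2}\sigma C^{1/2},\qquad U=({\bf 1}+iA)^{-1},\qquad R=C^{1/2}UC^{1/2},\qquad V=\tr\bigl[\log({\bf 1}+iA)-iA-\tfrac12A^2\bigr].
\ee
The operator $U$ is a contraction.

The exponential in \eqref{Wick} is proportional to $\int_{\cX} e^{-g|\sigma|^2/2-i\sum_c\tr\sigma_c\widehat M_c}d\sigma$. Integrating over $T$, we find for every source $J$
\be \label{IF}
\cZ_\Lambda\int e^{i\langle J,T\rangle+i\langle T,J\rangle}d\nu_\Lambda=\EE\bigl[e^{-V}e^{-\langle J,RJ\rangle}\bigr],\qquad \cZ_\Lambda=\EE\bigl[e^{-V}\bigr]>0 .
\ee
Here and below $\EE$ refers to the Gaussian measure associated to $g|\sigma|^2+\tr A^2$. Consequently
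\be \label{moments}
\cZ_\Lambda\int\prod_{i=1}^jT_{p^i}\overline T_{\bar p^{\,i}}\,d\nu_\Lambda=\EE\Bigl[e^{-V}\perm\bigl(R_{p^i\bar p^{\,i'}}\bigr)_{i,i'\leq j}\Bigr].
\ee

\subsection{Gaussian estimates}

Let $L$ run over the powers of two with $1\leq L\leq2\Lambda$. Let $P_L$ be the projection on the modes $\jb{p}\geq L$, and
\[
A_L=P_LAP_L,\qquad Q_L=g|\sigma|^2+\tr A_L^2,\qquad w_L(k,l)=L^{-1/2}\max(|k|,|l|,L)^{\alpha-3/2}.
\]
Denote by $\EE_L$ the Gaussian expectation associated to $Q_L$. Thus $A_1=A$ and $\EE_1=\EE$.

\begin{lemma} \label{lemma:coercive}
Uniformly in $L$, we have $Q_L(\sig0)\gtrsim|\sigma|_{w_L}^2$.
\end{lemma}

\prf If $L>\Lambda/4$ then $w_L\asymp1/g$, and there is nothing to prove. Otherwise, write $s_c(k)=\sigma_c(k,k)$ and $C_L=P_LC$. Then
\be \label{split}
\tr A_L^2=\sum_c\sum_{k\neq l}|\sigma_c(k,l)|^2\sum_qC_L(k,q)C_L(l,q)+\sum_pC_L(p)^2\Bigl(\sum_cs_c(p_c)\Bigr)^2 .
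\ee
For $k\neq l$, restrict $q$ to $[\ell/2,\ell]^n$ with $\ell=\max(|k|,|l|,2L)$. The coefficient of $|\sigma_c(k,l)|^2$ is then $\gtrsim\ell^{2-\alpha}\gtrsim1/w_L(k,l)$.

For the diagonal part, let $\ell_j=\min(2^{j+1}L,\Lambda)$ for $j=0,1,\dotsc$ until $\Lambda$ is reached. Let $m_{c,j}$ be the average of $s_c$ over $|k|\leq\ell_j$. Restricting the indices of the other colors to $[\ell_j/2,\ell_j]$ gives
\[
\sum_{|k|\leq\ell_j}\bigl(s_c(k)-m_{c,j}\bigr)^2\lesssim\ell_j^{\alpha-2}Q_L,\qquad\text{hence}\qquad (m_{c,j}-m_{c,j-1})^2\lesssim\ell_j^{\alpha-3}Q_L .
\]
Restricting all indices to $[\ell_0/2,\ell_0]$ then gives $(\sum_cm_{c,0})^2\lesssim\ell_0^{\alpha-3}Q_L$. Choose the representation of $\sigma$ in which all the $m_{c,0}$ are equal. Since $\alpha\geq3$, we obtain
\[
\sum_{|k|\leq\ell_j}s_c(k)^2\lesssim(j+1)^2\ell_j^{\alpha-2}Q_L .
\]
It remains to multiply by $2^{-j/2}\ell_j^{2-\alpha}$ and to sum over $j$. \qed

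\begin{lemma} \label{lemma:Gauss}
Uniformly in $L$, and with the convention $A_{1/2}=A$,
\begin{enumerate}
\item\label{G1} $\EE_L\|A_{L/2}\|_4^4\lesssim L^{1-\alpha}$, and $\|A_{L/2}\|_4^2\lesssim L^{-n/2}Q_L(\sigma)$ for every $\sigma$;
\item\label{G2} $Q_1\lesssim L^{\alpha-2}Q_L$, and $\log(\det Q_1/\det Q_L)\lesssim L^2\log(2L)$.
\end{enumerate}
Moreover, if $A^{<L}=({\bf 1}-P_L)A({\bf 1}-P_L)$, then $\EE\|A-A^{<L}\|_4^4\to0$ as $L\to\infty$, uniformly in $\Lambda$.
\end{lemma}

\prf
\begin{itemize}
\item {\it Item \ref{G1}}\;\; By Lemma \ref{lemma:coercive} we may replace $Q_L$ with $|\sigma|_{w_L}^2$. By the triangle inequality it suffices to treat one color. Then $A_{L/2}$ is a direct sum over $q$ of Gaussian Hermitian matrices. Let $\gamma_q(k,l)$ be the variances of their entries, and $r=\max(\jb{q},L)$. We have
\[
\gamma_q(k,l)\lesssim L^{-1/2}\,r^{3/2-\alpha}\,\max(|k|,r)^{-3/2}\max(|l|,r)^{-3/2}.
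\]
Wick's theorem bounds the fourth moment by
\be \label{fourth}
3\sum_q\sum_k\Bigl(\sum_l\gamma_q(k,l)\Bigr)^2\lesssim L^{-1}\sum_qr^{-2\alpha}\lesssim L^{1-\alpha}.
\ee
Bounding the norm $\|\cdot\|_4$ of each block by its norm $\|\cdot\|_2$ gives
\[
\|A_{L/2}\|_4^4\leq|\sigma|_{w_L}^4\sum_q\max_{k,l}\gamma_q(k,l)^2\lesssim L^{-n}|\sigma|_{w_L}^4 .
\]
The last statement of the lemma follows by dominated convergence from \eqref{fourth} with the weight $w_1$, keeping only the entries of $A-A^{<L}$.

\item {\it Item \ref{G2}}\;\; We have
\[
0\leq Q_1-Q_L\leq2\|({\bf 1}-P_L)A\|_2^2\lesssim\sum_c\sum_{|k|<L}\sum_l|\sigma_c(k,l)|^2\sum_{\jb{q}<L}C(k,q)C(l,q).
\]
The sum over $q$ is $\lesssim\min(1,L^2\jb{l}^{-\alpha})$. Its product with $w_L(k,l)$ is therefore $\lesssim L^{\alpha-2}$ for $|l|\leq L$, and $\lesssim(L/|l|)^{3/2}$ for $|l|>L$. By Lemma \ref{lemma:coercive} and the min-max principle, these numbers dominate the eigenvalues $\lambda_i$ of $Q_1-Q_L$ relative to $Q_L$. Hence $\max_i\lambda_i\lesssim L^{\alpha-2}$ and $\sum_i\log(1+\lambda_i)\lesssim L^2\log(2L)$.
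\end{itemize}
\qed

The factor $L^{1-\alpha}=L^3/L^n$ in \eqref{fourth} is the one which measures how close an $L\times L$ Wishart matrix with $L^n$ degrees of freedom is to a Gaussian matrix \cite{BDER}.

\subsection{The large field bound}

In the spirit of Nelson's argument for $\phi^4_2$ \cite{Nelson}, we sort the configurations according to the scale above which they are small.

\begin{prop} \label{prop:stable}
For every $\lambda>0$, uniformly in $\Lambda$ and in the seminorms $\cN$ on $\cX$ such that $\EE\,\cN^2\leq1$,
\[
\EE\bigl[\,|e^{-V}|\,e^{\lambda\cN}\bigr]\lesssim1 .
\]
In particular $\EE[\,|e^{-V}|\,\cN^j]\lesssim(\EE\,\cN^2)^{j/2}$ for every fixed $j$ and every seminorm.
\end{prop}

\prf Let $\cX_L$ be the set of $\sigma$ for which $L$ is the smallest scale such that $\tr A_L^4\leq L^{\alpha-2}$. These sets partition $\cX$, since $A_L=0$ at the last scale. The singular values of $A_L$ are bounded by those of $A$, so on $\cX_L$
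\[
\tr\log({\bf 1}+A^2)\geq\tr\log({\bf 1}+A_L^2)\geq\tr A_L^2-\tfrac12L^{\alpha-2}.
\]
As $|e^{-V}|=\exp\frac12\tr[A^2-\log({\bf 1}+A^2)]$, this means that $|e^{-V}|e^{-Q_1/2}\leq e^{L^{\alpha-2}/4}e^{-Q_L/2}$ on $\cX_L$. Therefore
\[
\EE\bigl[\,|e^{-V}|\,e^{\lambda\cN}\bigr]\leq\sum_Le^{L^{\alpha-2}/4}\Bigl(\frac{\det Q_1}{\det Q_L}\Bigr)^{1/2}\bigl(\EE_Le^{2\lambda\cN}\bigr)^{1/2}\bigl(\EE_L{\bf 1}_{\cX_L}\bigr)^{1/2}.
\]
By Item \ref{G2} of Lemma \ref{lemma:Gauss}, $\EE_L\cN^2\lesssim L^{\alpha-2}$, and the product of the first three factors is at most $\exp O(L^{\alpha-2}+L^2\log(2L))$.

On $\cX_L$ with $L>1$ we have $\|A_{L/2}\|_4>(L/2)^{(\alpha-2)/4}$. For $L$ large, Item \ref{G1} and Gaussian concentration bound the probability of this event by
\[
\exp\bigl(-cL^{(\alpha-2)/2}L^{n/2}\bigr)=\exp(-cL^\alpha),\qquad c>0 .
\]
Since $\alpha\geq3$, the series is bounded uniformly in $\Lambda$. \qed

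\section{The ultraviolet limit} \label{sec:limit}

\subsection{Convergence of the intermediate field}

We extend $A$ by zero to $\ell^2(\ZZ^D)$.

\begin{prop} \label{prop:conv}
The pair $(A,V)$ converges in law, for the norm $\|\cdot\|_4$ on $A$. In the limit $A$ is Gaussian and $V$ is an almost surely finite function of $A$. For every bounded continuous $F$, $\EE[e^{-V}F(A)]$ converges to the same expression in the limit.
\end{prop}

\prf We start with the covariance. Let $\cX_*$ be the space of infinite matrices $\sum_c\sigma_c\otimes{\bf 1}$ such that $Q_*=\sum_{p,p'}C_*(p)C_*(p')|\sigma_{pp'}|^2$ is finite. If $\phi$ is a real linear function of finitely many entries of $\sigma$, its variance is $\max_{\cX}(2\phi-Q_1)$. We claim that this converges to $\max_{\cX_*}(2\phi-Q_*)$.
\begin{itemize}
\item The maximizers have bounded $Q_1$. They converge entrywise along subsequences, and Fatou's lemma gives the upper bound.
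\item Separating each $\sigma_c$ into its trace and its traceless part shows that $|\sigma|^2\leq(2\Lambda+1)^{-n}\tr\sigma^2$. Thus $g|\sigma|^2\lesssim\sum_{p,p'}\Lambda^{-2\alpha}|\sigma_{pp'}|^2$, and $\Lambda^{-2\alpha}\lesssim C_*(p)C_*(p')$ inside the cutoff. For the restrictions of a fixed $\sigma\in\cX_*$, dominated convergence gives $Q_1\to Q_*$, which is the lower bound.
\end{itemize}
Hence $A^{<L}$ converges in law for each $L$.

We now write $V=-\frac i3\tr A^3+\tr\chi(A)$, where $\chi(0)=0$ and $\chi'(x)=-x^3/(1+ix)$. The second term is continuous for $\|\cdot\|_4$. As for the first one, $\tr A^3-\tr(A^{<L})^3$ is centered, and its derivative in the direction $\dot\sigma$ is $3\tr[(A^2-(A^{<L})^2)\dot A]$. Since $\|\dot A\|_2^2\leq Q_1(\dot\sigma)$, the Poincar\'e inequality gives
\[
\EE\bigl(\tr A^3-\tr(A^{<L})^3\bigr)^2\leq9\,\EE\|A^2-(A^{<L})^2\|_2^2\leq36\,\EE\bigl[\|A\|_4^2\,\|A-A^{<L}\|_4^2\bigr].
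\]
By Lemma \ref{lemma:Gauss}, the pair $(A^{<L},\tr(A^{<L})^3)$ approximates $(A,\tr A^3)$ uniformly in $\Lambda$. This proves the convergence in law, the limiting cubic term being the $L^2$ limit of $\tr(A^{<L})^3$.

Finally $|e^{-V}|\leq e^{\|A\|_4^4/4}$. Proposition \ref{prop:stable}, applied to a multiple of $\|A\|_4$, then shows that $e^{-V}$ is uniformly integrable. \qed

\medskip

We denote by $\EE_*$ the limiting Gaussian expectation and keep the notations $\sigma,A,U,R,V$, now with $C=C_*$. By Fatou's lemma and monotone convergence, Proposition \ref{prop:stable} remains true for the seminorms which depend on finitely many entries and for their increasing limits.

\subsection{Non-vanishing of the partition function}

There is no small parameter to keep the oscillatory integral $\cZ=\EE_*[e^{-V}]$ away from zero. We use the positivity of $\nu_\Lambda$ instead. Introduce the amputated resolvent
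\[
Y=C^{-1}(C-R)C^{-1}=i\sigma+C^{-1/2}AUAC^{-1/2}.
\]
If $e_p$ is the basis vector of index $p$ and $\cN_p=\|C^{1/2}\sigma e_p\|$, then
\be \label{Y}
|Y_{pp'}-i\sigma_{pp'}|\leq\cN_p\,\cN_{p'} .
\ee
When at least two indices of $p$ are of order $\jb{p}$, Lemma \ref{lemma:coercive} gives
\be \label{Np}
\EE_*\,\cN_p^2\lesssim\sum_l\max(|l|,\jb{p})^{-3/2}\lesssim\jb{p}^{-1/2}.
\ee

\begin{prop} \label{prop:Z}
We have $\cZ>0$.
\end{prop}

\prf We know that $\cZ=\lim\cZ_\Lambda\geq0$. Assume that $\cZ=0$. The left hand side of \eqref{IF} is bounded by $\cZ_\Lambda$ in modulus, so $\EE_*[e^{-V}e^{-\langle J,RJ\rangle}]=0$ for every finitely supported $J$. With $J=C^{-1}f$, this says that $\EE_*[e^{-V}e^{\langle f,Yf\rangle}]=0$. Each entry of $Y$ is bounded, and differentiating at $f=0$ gives
\be \label{permzero}
\EE_*\Bigl[e^{-V}\perm\bigl(Y_{p^i\bar p^{\,i'}}\bigr)_{i,i'\leq j}\Bigr]=0
\ee
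for all choices of indices. We will recover the moments of $\sigma$ from those permanents.

Let $O$ be a finitely supported Hermitian matrix on $\ell^2(\ZZ^D)$, and let $O_c$ be its partial trace over the colors other than $c$. For a large integer $r$, let $\pi_r$ be the projection on the mode $r$ in $\ell^2(\ZZ)$, and set
\[
O^{(r)}=\sum_cO_c\otimes\pi_r^{\otimes n}-n\,(\tr O)\,\pi_r^{\otimes D},
\]
where $O_c$ acts on the color $c$. The terms $\sigma_c(r,r)$ cancel in $\tr O^{(r)}\sigma$, so that $\tr O^{(r)}\sigma=\tr O\sigma$.

Multiply \eqref{permzero} by $\prod_{i=1}^jO^{(r+i)}_{\bar p^{\,i}p^i}$ and sum over the indices. The number of terms and their coefficients do not depend on $r$. In the expansion of the permanent there are two kinds of factors.
\begin{itemize}
\item A fixed point of the permutation gives $\tr O^{(r+i)}Y$. By \eqref{Y}, it differs from $i\tr O\sigma$ by at most a bounded linear combination of products $\cN_p\cN_{p'}$.
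\item For $i\neq i'$, the tuples $p^i$ and $\bar p^{\,i'}$ differ in at least two positions. The corresponding entry of $\sigma$ vanishes, and the entry of $Y$ is bounded by $\cN_{p^i}\cN_{\bar p^{\,i'}}$.
\end{itemize}
Let $r\to\infty$. By \eqref{Np}, Proposition \ref{prop:stable} and H\"older's inequality, only the identity permutation survives. We find $\EE_*[e^{-V}(\tr O\sigma)^j]=0$ for all $j\geq0$.

Proposition \ref{prop:stable} provides exponential moments, so $\EE_*[e^{-V}e^{i\tr O\sigma}]=0$ for every $O$. The integrable function $e^{-V}$ thus has a vanishing Fourier transform, and is zero almost surely. This is impossible since $V$ is finite. \qed

\subsection{Correlation functions}

{\noindent\bf Proof} of Theorem \ref{thm:main}. By Propositions \ref{prop:conv} and \ref{prop:Z}, the characteristic functions \eqref{IF} and the moments \eqref{moments} converge. Moreover $\int|T_p|^2d\nu_\Lambda\lesssim\jb{p}^{-\alpha}$. Since $D-\alpha=3$, the measures are tight in $H^{-s}$ for $s>3/2$. Hence they converge to a probability measure $\nu$.

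\begin{itemize}
\item {\it Item \ref{item2}}\;\; The 2-point function is diagonal by translation invariance on $U(1)^D$. It equals $C_*(p)\,\EE_*[e^{-V}U_{pp}]/\cZ$. As $A$ is almost surely compact, $U_{pp}\to1$ when $\jb{p}\to\infty$. Dominated convergence gives $G_2(p)\sim C_*(p)$.

\item {\it Item \ref{item4}}\;\; Let $c$ be the color of $k$ and $l$. By \eqref{split}, the off-diagonal entries $\sigma_c(k,l)$, $k<l$, are independent complex Gaussian variables. Their limiting variances are $1/B(k,l)$, where by \eqref{nocutoff}, for $|k|\neq|l|$,
\[
B(k,l)=\sum_qC_*(k,q)C_*(l,q)=\frac{k^2-l^2}{E_*(k)-E_*(l)}.
\]
Abbreviate $Y_{ij}=Y_{tp^i,tp^j}$. The 4-point function divided by $\prod_iC_*(tp^i)$ is $\EE_*[e^{-V}(Y_{12}Y_{34}+Y_{14}Y_{32})]/\cZ$. The entries of $\sigma$ in $Y_{14}$ and $Y_{32}$ vanish. By \eqref{Y}, \eqref{Np} and Proposition \ref{prop:stable}, this quantity is
\[
-\frac1{B(tk,tl)}\Bigl(\frac{\EE_*[e^{-V}|\zeta_t|^2]}{\cZ}+o(1)\Bigr),\qquad \zeta_t=\sqrt{B(tk,tl)}\ \sigma_c(tk,tl).
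\]
The variables $|\zeta_t|^2-1$ are orthonormal, so their integrals against a bounded truncation of $e^{-V}$ tend to zero. The truncation error is small uniformly in $t$, by the Cauchy--Schwarz inequality and Proposition \ref{prop:stable}. The bracket therefore tends to $1$, and $E_*(k)\sim a|k|^\alpha$ gives the announced equivalent. For a centered Gaussian measure with the symmetries of $\nu$, this moment would vanish.

\item {\it Item \ref{itemC}}\;\; Let $h$ be a finitely supported, traceless Hermitian matrix on $\ell^2(\ZZ)$. Then $\tr h\sigma_c$ is a linear function of finitely many entries of $\sigma$. Two integrations by parts in the intermediate field give
\[
\int(\tr h\widehat M_c)^2d\nu_\Lambda=g\tr h^2-\frac{g^2}{\cZ_\Lambda}\,\EE\bigl[e^{-V}(\tr h\sigma_c)^2\bigr]\ \longrightarrow\ 0 .
\]
Let $F_L$ be the part of $\tr h\widehat M_c$ coming from $\jb{q}>L$, and let $O=C^{1/2}(h\otimes{\bf 1}_{\jb{q}>L})C^{1/2}$. By \eqref{moments},
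\[
\cZ_\Lambda\int F_L^2\,d\nu_\Lambda=\EE\Bigl[e^{-V}\Bigl(\bigl(\tr(U-{\bf 1})O\bigr)^2+\tr UOUO\Bigr)\Bigr].
\]
We have $|\tr(U-{\bf 1})O|\leq|\tr AO|+\|A\|_4^2\|O\|_2$ and $\EE(\tr AO)^2\leq\|O\|_2^2$. Proposition \ref{prop:stable} then bounds the right hand side by a constant times $\|O\|_2^2\lesssim L^{2-\alpha}$. Letting $\Lambda\to\infty$, the part of $\tr h\widehat M_c$ coming from $\jb{q}\leq L$ has second moment $O(L^{2-\alpha})$ under $\nu$. Off-diagonal matrices $h$ give the first identity. The choice $h=\pi_0-\pi_k$, together with \eqref{nocutoff}, gives the second one.
\end{itemize}
\qed

\section{Conclusion}

We have constructed an interacting continuum limit of the $T^4_D$ model in every rank where it is perturbatively non-renormalizable. Its ultraviolet behavior is governed by a non-Gaussian fixed point with anomalous dimension $5-D$. No counterterm is needed beyond those already present in the bare action. The analogy between $T^4_D$ and $\phi^4_{D-1}$, accurate for power counting, thus gives the wrong answer on the existence of the theory.

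The method has three steps.
\begin{itemize}
\item The melonic equation is solved near a scaling solution. Convexity takes care of the infrared modes.
\item The two bare parameters are tuned by a degree argument, and Descartes' rule guarantees that the resulting action is stable.
\item With the resummed propagator, the non-melonic contributions gain a power of the scale. They can then be controlled without a small coupling.
\end{itemize}

Several questions remain open. We have shown that the dimensionless bare coupling stays between two positive constants, but not that it converges. We have built one continuum theory in each rank, and have not classified the relevant deformations of the fixed point. Their exponents should be read off from the multiplier of ${\bf 1}+\frac n2\cK\cL$, continued off the line used in Lemma \ref{lemma:positive}. Finally, it would be natural to add the enhanced necklace interactions of \cite{BDR}. Their intermediate fields fluctuate at leading order, so the melonic equation would have to be replaced with a planar one.

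\end{document}
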